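\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\lam{\lambda}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\bn{\mathbf{n}}
\def\crs{\mathrm{cr}}
\def\ins{\mathrm{in}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Counting $H$-free graphs in the ordered regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a strictly $2$-balanced, edge-critical graph of chromatic number $r+1\ge3$, such as a clique or an odd cycle. We determine, up to a factor $1+o(1)$, the number of $H$-free graphs with $n$ vertices and $m$ edges from $m=Cn^{2-1/m_2(H)}$, where such graphs are only approximately $r$-partite, to beyond the point where almost all of them are $r$-partite. For cliques this solves a problem of Jenssen, Perkins and Potukuchi, who treated triangles with $m\ge\frac{13}{56}n^{3/2}\sqrt{\log n}$.

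As a consequence we obtain the sharp threshold and scaling window for a random $H$-free graph to be $r$-partite. For general $H$ the threshold was known only up to a constant factor. We also show that at any constant fraction of this threshold, the edges inside the parts of the max cut form a conditioned exponential random graph with boundedly many parameters. Corresponding results hold for $G(n,p)$ conditioned on being $H$-free.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A forbidden subgraph $H$ raises three questions: how dense an $H$-free graph can be, how many $H$-free graphs there are, and what most of them look like. The answers are closely linked when $H$ is \emph{edge-critical}, meaning that deleting some edge lowers its chromatic number. If $\chi(H)=r+1\ge3$, then the largest $H$-free graphs are $r$-partite~\cite{Sim}, and so are almost all $H$-free graphs. The latter was proved for triangles by Erd\H{o}s, Kleitman and Rothschild~\cite{EKR}, for cliques by Kolaitis, Pr\"omel and Rothschild~\cite{KPR}, and in general by Pr\"omel and Steger~\cite{PS}.

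The picture changes when the graphs are sparse. Let $\cF(n,m)$ be the set of $H$-free graphs on $[n]$ with $m$ edges. Suppose that $H$ has $h$ vertices and $k$ edges and is \emph{strictly $2$-balanced}: every proper subgraph $W$ with at least three vertices satisfies
\[
\frac{e(W)-1}{v(W)-2}<m_2:=\frac{k-1}{h-2}.
\]
\emph{Throughout the paper, $H$ is a fixed strictly $2$-balanced, edge-critical graph with $\chi(H)=r+1\ge3$.}

\begin{theorem}[Engelberg, Samotij, Warnke~\cite{ESW}]\label{thmESW}
There are $c_H,C_H>0$ such that almost all graphs in $\cF(n,m)$ are $r$-partite if $m\ge C_Hn^{2-1/m_2}(\log n)^{1/(k-1)}$, and almost none are if $n\ll m\le c_Hn^{2-1/m_2}(\log n)^{1/(k-1)}$.
\end{theorem}

The sharp constant was found for odd cycles by Osthus, Pr\"omel and Taraz~\cite{OPT}, and for cliques by Balogh, Morris, Samotij and Warnke~\cite{BMSW}. Above this threshold, counting $H$-free graphs amounts to counting $r$-partite graphs. At the other extreme, asymptotic formulas for $m\le n^{2-1/m_2-\eps}$ follow from the work of Wormald~\cite{Wor}, Stark and Wormald~\cite{SW}, and Mousset, Noever, Panagiotou and Samotij~\cite{MNPS}.

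Approximate $r$-partite structure sets in at $m=\Theta(n^{2-1/m_2})$, a logarithmic power below the threshold of Theorem~\ref{thmESW}; see~\cite{Luc,BMS,ST}. We call the range $m\ge Cn^{2-1/m_2}$, with $C$ a large constant, the \emph{ordered regime}. Recently Kwan and Pham~\cite{KP} and Jenssen, Perkins, Potukuchi and Simkin~\cite{JPPS2} obtained variational formulas for the \emph{logarithm} of the probability of $H$-freeness throughout the scale $m=\Theta(n^{2-1/m_2})$. These determine $|\cF(n,m)|$ up to a factor $e^{o(m)}$.

To our knowledge, the only asymptotic formula for $|\cF(n,m)|$ in the ordered regime below the $r$-partite threshold is that of Jenssen, Perkins and Potukuchi~\cite{JPP}. It covers $H=K_3$ and $m\ge\frac{13}{56}n^{3/2}\sqrt{\log n}$. They ask for a formula for $K_{r+1}$ at every constant fraction of the threshold~\cite[Problem 1]{JPP}, and whether the distribution of the defect edges can be characterized more generally~\cite[Question 2]{JPP}. They identify two obstacles. The number of cumulants to be controlled grows as the density falls. Moreover, for $r\ge3$ the cluster expansion that they use becomes a hypergraph cluster expansion, which may well diverge.

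Here we give an asymptotic formula for every $H$ as above, in the whole ordered regime.

\subsection{Main results}

Let $\Pi=(V_1,\dots,V_r)$ be a partition with part sizes $\bn=(n_1,\dots,n_r)$. A pair of vertices is \emph{internal} if it lies in one part, and \emph{crossing} otherwise. Let $e(\Pi)$ be the number of crossing pairs. The internal edges of a graph $G$ form its \emph{defect graph} $D$. We identify graphs with their edge sets, and ``max cut'' always means a maximum $r$-cut.

For a pair $x\subset V_i$, let $M_i(\bn)$ be the number of copies of $H$ whose only internal pair is $x$. This is a polynomial in $\bn$ of degree $h-2$. For $H=K_{r+1}$ it equals $\prod_{j\ne i}n_j$. In variables $y$ and $z=(z_1,\dots,z_r)$, define
\begin{equation}\label{eqXi}
\Xi(y,z)=\sum_{G\ H\text{-free}}y^{|G\setminus D|}(1-y)^{e(\Pi)-|G\setminus D|}\prod_{i=1}^r\Big(z_i\,e^{M_i(\bn)y^{k-1}}\Big)^{|D[V_i]|}.
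\end{equation}
Let $B_j(\bn;y,z)$ be the homogeneous part of degree $j$ in $(y,z)$ of the formal power series $\log\Xi$. It is a polynomial in $\bn,y,z$ with rational coefficients, computed from the graphs with at most $j$ edges. For example, $B_1=\sum_i\binom{n_i}2z_i$.

Given an integer $J$ and $\lam>0$, put $p=\lam/(1+\lam)$ and $\bn_0=(n/r,\dots,n/r)$, and define
\begin{align}
f(\bn,\lam)&=\sum_{j=1}^JB_j(\bn;p,z),\qquad\text{where } z_i=\lam e^{-M_i(\bn)p^{k-1}},\label{eqf}\\
F(\lam)&=\Big(1-\frac1r\Big)\frac{n^2}2\log(1+\lam)+f(\bn_0,\lam),\notag\\
\tau&=\log(1+\lam)-\tfrac12(\partial_{n_1}-\partial_{n_2})^2f(\bn_0,\lam),\qquad\sigma^2=(\lam\partial_\lam)^2F(\lam).\notag
\end{align}
Finally, let $p_0=\frac{2r}{r-1}\cdot\frac m{n^2}$ and $\mu_0=n^{h-2}p_0^{k-1}$.

\begin{theorem}\label{thmCount}
There are constants $C,K$, depending only on $H$, such that the following holds. Suppose that $Cn^{2-1/m_2}\le m\le n^{2-1/m_2}\log n$, and let $J=\lceil K(1+\mu_0^{-1}\log n)\rceil$. Then the equation $\lam F'(\lam)=m$ has a unique solution $\lam\in[p_0/2,2p_0]$, and
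\[
|\cF(n,m)|\sim\frac{r^n}{r!}\Big(\frac r{n\tau}\Big)^{(r-1)/2}\frac{e^{F(\lam)}}{\lam^m\sqrt{2\pi\sigma^2}}.
\]
If $\mu_0\to\infty$, then $\tau\sim p_0$ and $\sigma^2\sim m$.
\end{theorem}

Larger values of $m$ are covered by Theorem~\ref{thmESW}. If $m$ is any constant multiple of $n^{2-1/m_2}(\log n)^{1/(k-1)}$, then $\mu_0=\Theta(\log n)$ and $J$ is bounded. The function $f(\bn_0,\lam)$ is then a fixed polynomial in $n$, $p$ and $z_1$. Taking $H=K_{r+1}$ solves~\cite[Problem 1]{JPP}. For triangles, $B_1$ and the part of $B_5$ that is quadratic in $z$ give, to leading order, the two terms in the exponent of~\cite[Theorem 2.1]{JPP}.

The term $B_1$ alone locates the $r$-partite threshold. Let $\pi_H=\lim_{a\to\infty}a^{2-h}M_1(a,\dots,a)$, define $\theta_H>0$ by $r^{2-h}\pi_H\theta_H^{k-1}=2-1/m_2$, and put
\[
m_H=\frac{r-1}{2r}\,\theta_H\,n^{2-1/m_2}(\log n)^{1/(k-1)},\qquad\Lambda=\frac{n^2p_0}{2r}\,e^{-M_1(\bn_0)p_0^{k-1}}.
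\]

\begin{theorem}\label{thmSharp}
If $n^{2-1/m_2}\ll m\le n^{2-1/m_2}\log n$, then the proportion of graphs in $\cF(n,m)$ that are $r$-partite is $\exp(-(1+o(1))\Lambda+o(1))$. Consequently, for fixed $\eps>0$, almost all graphs in $\cF(n,m)$ are $r$-partite if $m\ge(1+\eps)m_H$, and almost none are if $n\ll m\le(1-\eps)m_H$.
\end{theorem}

This contains the sharp thresholds of~\cite{OPT,BMSW}. The constant $\theta_H$ is the one found by Hoshen and Samotij~\cite{HS} for Simonovits's theorem in random graphs.

Our last result answers~\cite[Question 2]{JPP} for this class of graphs.

\begin{theorem}\label{thmStructure}
In the setting of Theorem~\ref{thmCount}, let $G$ be uniform in $\cF(n,m)$.
\begin{enumerate}
\item With probability $1-\exp(-n^{\Omega(1)})$, the graph $G$ has a unique max cut $\Pi$, and its defect graph has maximum degree $O(p_0n/\mu_0^3)$.
\item Fix $c_0>0$, suppose that $\mu_0\ge c_0\log n$, and order the parts of $\Pi$ at random. There is a constant $K'=K'(H,c_0)$ such that, up to $o(1)$ in total variation, $(\Pi,D)$ is generated as follows. Choose the sizes $\bn$ with probability proportional to $e^{-\tau|\bn-\bn_0|^2/2}$, and choose $\Pi$ uniformly with these sizes. Then choose $D$ from the exponential random graph with weights
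\[
\lam^{|D|}\exp\Big(\sum_{W\subseteq D,\ |W|\le K'}\psi(W)\Big),
\]
conditioned on being sparse in the sense of Definition~\ref{defSparse}. The numbers $\psi(W)$ are given by~\eqref{eqPsi}. They depend only on $\lam$, $\bn$, and the isomorphism type of $W$ with its vertices labelled by their parts.
\end{enumerate}
\end{theorem}

\subsection{Methods}

As in~\cite{JPP}, we work with the partition function of $H$-free graphs, split it according to the max cut, and pass to a fixed number of edges by a local limit theorem. The two main steps are done differently.

The first step computes the weight of the graphs aligned with one partition. We do not show that the series $\sum_jB_j$ converges. Indeed, after the substitution in~\eqref{eqf}, $\Xi$ counts \emph{all} $H$-free graphs, whereas we want only those aligned with $\Pi$. We show that the first $O(\log n)$ terms count exactly this subfamily, up to a factor $1+o(1)$.

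The tool is Weitz's recursion for marginals~\cite{Wei}, in its hypergraph form~\cite{LL,BB}. Estimating marginals recursively and integrating them is also the strategy behind the logarithmic estimates of~\cite{JPPS1}. We stop the recursion at depth $\log^2n$. Up to this depth too few pairs have been pinned to disturb the partition. The factor $e^{M_iy^{k-1}}$ in~\eqref{eqXi} cancels the cost of keeping a defect edge out of every copy of $H$. With this cancellation, the truncated recursion is a contraction on a large complex polydisc, which bounds all of its Taylor coefficients at once. The passage from contraction to analyticity follows~\cite{PR,SS}, and approximation by a truncated Taylor series is in the spirit of Barvinok~\cite{Bar}.

The second step shows that a typical $H$-free graph has \emph{no} vertex of large defect degree. Containers and Janson's inequality give estimates with errors proportional to the number of edges, which are too crude to detect one vertex. We therefore replace a bad vertex by many independent clones, apply the crude estimates to the enlarged graph, and take a root. This step also uses a device from~\cite{BMSW}, namely passing to a maximal bounded-degree subgraph of the defect graph.

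\subsection{Outlook}

Our constant $C$ is large, and we do not reach the phase transition inside the window $m=\Theta(n^{2-1/m_2})$. Doing so would require information about the optimizers of the variational problems in~\cite{KP,JPPS2}. Both hypotheses on $H$ are used in an essential way, and it would be interesting to find the analogue of~\eqref{eqXi} without either of them.

\subsection{A note on asymptotic notation}

All limits are as $n\to\infty$, and $n$ is assumed large. Implicit constants, and the constants $c,C>0$, depend only on $H$ unless stated otherwise. The latter may change from line to line. A quantity is \emph{negligible} if it is $O(\exp(-n^c))$.

\section{Results for Erd\H{o}s--R\'enyi random graphs}

Put $\lam=p/(1-p)$, $p_*=n^{-1/m_2}$ and $\mu=n^{h-2}p^{k-1}=(p/p_*)^{k-1}$. Let $Z(\lam)=\sum_G\lam^{|G|}$, summed over the $H$-free graphs on $[n]$. The probability that $G(n,p)$ is $H$-free is $(1-p)^{\binom n2}Z(\lam)$. Conditioned on this event, $G(n,p)$ has law $\P_\lam(G)=\lam^{|G|}/Z(\lam)$.

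\begin{theorem}\label{thmGnp}
There are constants $C,K$ such that, uniformly for $Cp_*\le p\le p_*\log^2n$ and $K(1+\mu^{-1}\log n)\le J\le\log^2n$,
\[
Z(\lam)\sim\frac{r^n}{r!}\Big(\frac r{n\tau}\Big)^{(r-1)/2}e^{F(\lam)}.
\]
Except with negligible probability, a sample from $\P_\lam$ has a unique max cut, and its defect graph has maximum degree at most $pn/\mu^3$. The part sizes are within $o(1)$ in total variation of the law proportional to $e^{-\tau|\bn-\bn_0|^2/2}$.
\end{theorem}

\begin{theorem}\label{thmGnpERG}
If in addition $\mu\ge c_0\log n$ for a fixed $c_0>0$, then Theorem~\ref{thmStructure}(2) holds for a sample from $\P_\lam$.
\end{theorem}

\section{Proof roadmap}\label{secRoadmap}

From now on $Cp_*\le p\le p_*\log^2n$, where $C$ is chosen after all other constants that depend only on $H$. Thus $\mu$ exceeds any such constant and is at most a power of $\log n$. Set
\[
\ell=\log(1+\lam),\qquad d=\lfloor pn/\mu^3\rfloor,\qquad L=\lceil\log^2n\rceil.
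\]
A partition of a set of any size into $r$ parts is \emph{balanced} if all its part sizes lie in $[n/(2r),2n/r]$. For a set $W$ of pairs, $W_\crs$ and $W_\ins$ denote its crossing and internal pairs.

The leading homogeneous part of $M_i$ has nonnegative coefficients, and it is nonzero because $H$ is edge-critical. Hence $M_i(\bn)=\Theta(n^{h-2})$ for balanced $\bn$. For the same reason, there is a constant $\beta>0$ such that $M_i(\bn)(\lam'/(1+\lam'))^{k-1}$ has real part $\Theta(\mu)$ on the complex polydisc
\[
\cU=\{(\bn,\lam'):|n_i-n/r|\le\beta n\text{ for all }i,\ |\lam'-\lam|\le\beta\lam\}.
\]
We may therefore fix $c_1>0$ so small that
\[
q:=pe^{-c_1\mu}
\]
is an upper bound for the numbers $|z_i|$ of~\eqref{eqf} on $\cU$, and for $\lam\exp(-2^{-k}M_i(\bn)p^{k-1})$ when $\bn$ is balanced. We also put $R=\min\{e^{c_1\mu/(4k)},n^{\gamma/2}\}$, with $\gamma$ as in Section~\ref{secCopies}.

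For a balanced $\Pi$, let $\cG_\Pi$ be the set of $H$-free graphs on its vertex set with $\Delta(D)\le d$. Let $Z_\Pi=\sum_{G\in\cG_\Pi}\lam^{|G|}$, and let $\P_\Pi$ be the corresponding measure. Put $Z^*=\frac1{r!}\sum_\Pi Z_\Pi$, summed over the balanced ordered partitions of $[n]$. Let $\P^*$ be the law of $(\Pi,G)$ obtained by choosing $\Pi$ with probability proportional to $Z_\Pi$ and then sampling $G$ from $\P_\Pi$.

\begin{prop}\label{propFirst}
The quantity $|Z(\lam)/Z^*-1|$ is negligible, as is the total variation distance between $\P_\lam$ and the law of $G$ under $\P^*$. Except with negligible probability under $\P^*$, the partition $\Pi$ is the unique max cut of $G$ up to the order of its parts.
\end{prop}

\begin{prop}\label{propExpansion}
Let $J$ be as in Theorem~\ref{thmGnp}. Uniformly over balanced $\Pi$,
\[
\log Z_\Pi=e(\Pi)\ell+f(\bn,\lam)+o(1).
\]
Moreover, $f=O(n^2q)$ both for balanced $\bn$ and on $\cU$, and $f(\bn_0,\lam)=(1+O(1/R))B_1(\bn_0;p,z)$.
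\end{prop}

Sections~\ref{secTools}--\ref{secUnique} contain preparatory results. Proposition~\ref{propExpansion} and Theorem~\ref{thmGnp} are proved in Section~\ref{secOrdered}, Theorem~\ref{thmGnpERG} in Section~\ref{secERG}, and the results for fixed $m$ in Section~\ref{secFixedM}. Proposition~\ref{propFirst} is proved in Section~\ref{secFirst}, using only Sections~\ref{secTools}--\ref{secUnique}.

\section{Tools and preliminaries}\label{secTools}

\subsection{Copies of $H$}\label{secCopies}

The letter $A$ denotes a copy of $H$, viewed as a set of $k$ pairs, on a ground set of at most $2n$ vertices. A nonempty set $W$ of pairs that covers $v(W)$ vertices lies in $O(n^{h-v(W)})$ copies. By strict $2$-balance we can fix $\gamma>0$ such that
\begin{equation}\label{eqBalance}
n^{h-v(W)}p_*^{k-|W|}\le n^{-10k\gamma}\qquad\text{for all }W\subsetneq H\text{ with }|W|\ge2.
\end{equation}
Taking $W$ to be $H$ minus an edge, or a path with two edges, gives $p_*\le n^{-10k\gamma}$ and $np_*\ge n^{10k\gamma}$. Also,
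\begin{equation}\label{eqMu}
n^{h-v(W)}p^{k-|W|}\le\mu\qquad\text{for all nonempty }W\subseteq H.
\end{equation}
Let $x$ be a pair, let $P$ be a set of at most $n^\gamma$ other pairs, and let $\rho=O(n^\gamma p_*)$. Summing~\eqref{eqBalance} over the possible sets $W=A\cap(P\cup\{x\})$ gives
\begin{equation}\label{eqPins}
\sum_{\substack{A\ni x,\ A\cap P\ne\emptyset\\A\not\subseteq P\cup\{x\}}}\rho^{|A\setminus(P\cup\{x\})|}=O(n^{-8k\gamma}).
\end{equation}

\begin{lemma}\label{lemClean}
The graph $H$ is $2$-connected. Moreover, suppose that $x\in A$ and that $P$ is a set of pairs with $V(A)\cap V(P)\subseteq x$. Then $A$ is the only copy of $H$ in $A\cup P$ that meets $A\setminus\{x\}$.
\end{lemma}

\begin{proof}
Since $H$ contains a cycle, $m_2>1$ and $H$ has no isolated vertices. Suppose that a copy of $H$ splits into nonempty edge sets $W_1,W_2$ that share at most one vertex. Adding the inequalities $|W_i|-1\le m_2(v(W_i)-2)$ gives $k-2\le m_2(h-3)=k-1-m_2$, a contradiction. So $H$ is $2$-connected.

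Now let $A'\ne A$ be a copy in $A\cup P$ that meets $A\setminus\{x\}$. Put $W_1=A'\cap(A\setminus\{x\})$ and $W_2=A'\setminus W_1$. Then $W_2$ contains a pair outside $A$, and $W_1,W_2$ share exactly the two ends of $x$. Since $W_1\cup\{x\}\subseteq A$, we have $|W_1|\le m_2(v(W_1)-2)$. Since $W_2$ is a proper subgraph of $A'$ with at least three vertices, $|W_2|-1<m_2(v(W_2)-2)$. Adding these gives $k-1<m_2(h-2)$, which is false.
\end{proof}

\subsection{The tree recursion}

Let $\cH$ be a hypergraph on a finite set $\Omega$ whose edges are nonempty and have size at most $k$. Repeated edges are allowed. Give each $x\in\Omega$ an activity $\lam_x$.

A \emph{state} $S=(P,\cR)$ consists of a set $P\subseteq\Omega$ of \emph{pins} and a set $\cR$ of \emph{deleted} edges, each meeting $P$, such that no undeleted edge lies inside $P$. A set $I\subseteq\Omega\setminus P$ is independent in $S$ if $I\cup P$ contains no undeleted edge. Let $Z_S$ be the sum of $\prod_{x\in I}\lam_x$ over such $I$. Let $\P_S$ be the corresponding measure, and put $\pi_S(x)=\P_S(x\in I)$. We omit $S$ from the notation when $P=\emptyset$. An element $x\notin P$ is \emph{blocked} if some undeleted edge lies in $P\cup\{x\}$, in which case $\pi_S(x)=0$.

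Suppose that $x$ is unblocked, and let $A_1,\dots,A_s$ be the undeleted edges containing it. Put $S_a=(P\cup\{x\},\cR\cup\{A_a,\dots,A_s\})$ for $1\le a\le s+1$. Restoring these edges one at a time gives
\begin{equation}\label{eqOdds}
\frac{\pi_S(x)}{1-\pi_S(x)}=\lam_x\frac{Z_{S_{s+1}}}{Z_{S_1}}=\lam_x\prod_{a=1}^s\Big(1-\P_{S_a}\big(A_a\setminus(P\cup\{x\})\subseteq I\big)\Big).
\end{equation}
List the elements of $A_a\setminus(P\cup\{x\})$ as $x_{a1},x_{a2},\dots$. Let $S_{ab}$ be obtained from $S_a$ by pinning $x_{a1},\dots,x_{a,b-1}$. If at some point $x_{ab}$ is blocked in $S_{ab}$, then the probability in~\eqref{eqOdds} is zero. Otherwise we call $A_a$ \emph{live}, and the probability is $\prod_b\pi_{S_{ab}}(x_{ab})$. Thus $\pi_S(x)=\Phi_{S,x}(u)$ with inputs $u_{ab}=\pi_{S_{ab}}(x_{ab})$, where
\begin{equation}\label{eqRec}
\Phi_{S,x}(u)=\frac Q{1+Q},\qquad Q=\lam_x\prod_{A_a\text{ live}}\Big(1-\prod_bu_{ab}\Big).
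\end{equation}
This is the recursion of~\cite{Wei,LL,BB}. It is an identity of rational functions in the activities, and each step adds fewer than $k$ pins.

Suppose now that the activities, together with certain \emph{centres} $c_x$, are analytic functions of a parameter $w$ on a closed polydisc $\mathbb D$ about the origin, and that they all vanish at $w=0$. For unblocked $x$, define the \emph{truncated marginals} by $\pi^0_S(x)=c_x$ and $\pi^{l+1}_S(x)=\Phi_{S,x}(u)$, where $u_{ab}=\pi^l_{S_{ab}}(x_{ab})$.

\begin{lemma}\label{lemTree}
Let $\omega_x>0$ for $x\in\Omega$. Suppose that for all $w\in\mathbb D$, all states with at most $kL$ pins, and all unblocked $x$,
\begin{equation}\label{eqHyp}
|u_{ab}-c_{x_{ab}}|\le3\omega_{x_{ab}}\text{ for all }a,b\quad\Longrightarrow\quad|Q|\le\tfrac12\text{ and }|\Phi_{S,x}(u)-c_x|\le\omega_x.
\end{equation}
Then the following hold for unblocked $x$.
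\begin{enumerate}
\item The function $\pi^L(x)$ is analytic on $\mathbb D$ and is within $\omega_x$ of $c_x$. Its Taylor series agrees with that of $\pi(x)$ up to total degree $L$.
\item Fix $w\in\mathbb D$. Suppose that numbers $\hat\pi_S(x')$ are within $\omega_{x'}$ of $c_{x'}$ and satisfy the recursion~\eqref{eqRec} up to an additive error $\eta\omega_{x'}$, for all states with at most $kL$ pins and all unblocked $x'$. Then $|\hat\pi(x)-\pi^L(x)|\le(2^{-L}+2\eta)\omega_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Analyticity and the bound in (1) follow by induction on the depth. Both $\pi_S(x)$ and $\pi_S^0(x)$ vanish at $w=0$. Since $Q$ contains the factor $\lam_x$, each application of~\eqref{eqRec} raises the order of vanishing of their difference by at least one. This proves (1).

For (2), measure each coordinate from its centre, in units of $\omega$. Then $\Phi_{S,x}$ maps the polydisc of radius $3$ into the disc of radius $1$. By Cauchy's estimate along complex lines, it is $\frac12$-Lipschitz in the maximum norm on the polydisc of radius $1$. Iterating $L$ times gives (2).
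\end{proof}

The simplest case gives a truncated cluster expansion, which we use in Section~\ref{secERG}.

\begin{cor}\label{corCluster}
Let $Z_\cH$ be the independence polynomial of $\cH$, and write $\log Z_\cH(\lam)=\sum_ja_j\lam^j$ as a formal series. Let $0<\rho\le1/10$. Suppose that for every $x$ and every set $P$ of at most $kL$ other elements,
\[
\sum_{A\in\cH:\ x\in A\not\subseteq P\cup\{x\}}(6\rho)^{|A\setminus(P\cup\{x\})|}\le\frac1{10}.
\]
Then $|a_j|\le2|\Omega|\rho^{1-j}$ for $j\le L$. Moreover, for $0\le\lam\le\rho/2$ and $J'\le L$,
\[
\Big|\log Z_\cH(\lam)-\sum_{j\le J'}a_j\lam^j\Big|\le4|\Omega|\lam\big((\lam/\rho)^{J'}+2^{-L}\big).
\]
\end{cor}

\begin{proof}
Take $\mathbb D=\{|\lam|\le\rho\}$, $c_x=0$ and $\omega_x=2\rho$. Then $|Q|\le\rho e^{1/10}$, so~\eqref{eqHyp} holds. By Cauchy's estimate, the $j$th Taylor coefficient of $\pi^L(x)$ has modulus at most $2\rho^{1-j}$. For real $\lam$ the true marginals lie in $[0,\lam]$. So Lemma~\ref{lemTree}(2), applied with $\lam$ in place of $\rho$, gives $|\pi(x)-\pi^L(x)|\le2^{1-L}\lam$. Both claims now follow from the identity $\lam\partial_\lam\log Z_\cH=\sum_x\pi(x)$, the second by integration.
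\end{proof}

\subsection{Other probabilistic tools}

We use the inequalities of Chernoff and Harris. We also use Janson's inequality in the following form~\cite[Theorem 2.18(ii)]{JLR}. A $p$-random set contains none of the sets $W_1,W_2,\dots$ with probability at most
\[
\exp\bigg(-\Big(\sum_ip^{|W_i|}\Big)^2\Big/\sum_{i,j:\,W_i\cap W_j\ne\emptyset}p^{|W_i\cup W_j|}\bigg).
\]

Under $\P_\lam$, $\P_\Pi$ and the measures of the next section, each pair is present with conditional probability at most $p$, given all other pairs. We refer to this as \emph{domination}.

\begin{lemma}\label{lemUniform}
Let $d\le\Delta\le pn$. Under $\P_\lam$ or $\P_\Pi$, except with negligible probability, every vertex set $X$ with $|X|\le\Delta/(100p)$ spans at most $\Delta|X|/8$ edges.
\end{lemma}

\begin{proof}
By domination, a given set of size $s$ fails with probability at most $(4eps/\Delta)^{\Delta s/8}\le e^{-\Delta s/4}$. There are at most $(2n)^s$ such sets, and $d\ge n^{9k\gamma}$.
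\end{proof}

\section{Subgraph probabilities for a fixed partition}

Fix a balanced partition $\Pi$ of a set $V$, and fix $t\in[0,1]$. Let $\cH$ be the hypergraph of copies of $H$ on the pairs of $V$. Give crossing pairs activity $\lam$ and internal pairs activity $t\lam$.

Given a state $S$ and integer \emph{caps} $0\le d_v\le d$, the \emph{capped measure} is $\P_S$ conditioned on each vertex $v$ lying in at most $d_v$ internal pairs of $I$. With no pins, $t=1$ and all caps equal to $d$, this is $\P_\Pi$. Conditioning on the presence of a pair amounts to pinning it and, if it is internal, lowering two caps by one.

For an internal pair $x$, call a copy $A$ \emph{clean} if $A_\ins=\{x\}$ and $V(A)\cap V(P)\subseteq x$. A clean copy is disjoint from $P$, so it is undeleted. By Lemma~\ref{lemClean} it is live. If $x\subset V_i$, the number of clean copies is $M_i(\bn)-O(|P|n^{h-3})$.

\begin{lemma}\label{lemApriori}
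The following hold in every capped measure.
\begin{enumerate}
\item If $|P|\le n^\gamma$, then an unblocked crossing pair is present with probability $p(1-O(\mu^{-2}))$.
\item If $|P|+|W|\le n^\gamma/2$, then $\P(W\subseteq I)\le p^{|W_\crs|}q^{|W_\ins|}$.
\item If $|P|\le n^\gamma/4$, then except with negligible probability every vertex lies in fewer than $d$ internal pairs of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given the rest of $I$, the pair $x$ is present with probability $p$, unless $A\setminus\{x\}\subseteq I\cup P$ for some undeleted $A\ni x$. By domination and~\eqref{eqPins}, the copies meeting $P$ contribute $O(n^{-8k\gamma})$ to the probability of this event.

Every other copy $A$ contains an internal pair $x'$, and $\P(A\setminus\{x\}\subseteq I)\le\P(x'\in I)p^{k-2}$. Because of the caps, $I$ has at most $2d$ internal pairs that touch $x$, and each of them lies in $O(n^{h-3})$ copies with $x$. It has at most $nd$ other internal pairs, and each lies in $O(n^{h-4})$ copies with $x$. So these copies contribute $O(dn^{h-3}p^{k-2})=O(\mu^{-2})$.

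(2) By successive conditioning, it suffices to show that an unblocked internal pair $x\subset V_i$ is present with probability at most $q$. Lowering caps can only decrease a partition function. So the right side of~\eqref{eqOdds}, computed with the given caps, is an upper bound for the odds of $x$. There are at least $M_i/2$ clean copies. By (1), each contributes a factor at most $1-(p/2)^{k-1}$. Hence the odds are at most $\lam\exp(-2^{-k}M_ip^{k-1})\le q$.

(3) Let $l=\lfloor n^\gamma/4\rfloor$, so that $l\le d/2$. By (2), a given vertex lies in $d$ internal pairs of $I$ with probability at most $\binom nlq^l/\binom dl\le(2nq/d)^l\le e^{-l}$.
\end{proof}

\begin{lemma}\label{lemInsert}
Let $\Pi'$ be obtained from a balanced partition $\Pi$ of $V$ by deleting a vertex $v\in V_i$. Then
\[
Z_\Pi\ge Z_{\Pi'}(1+\lam)^{|V\setminus V_i|}e^{-d/100}.
\]
\end{lemma}

\begin{proof}
Sample $G'$ from $\P_{\Pi'}$. Lemma~\ref{lemApriori} applies to $\Pi'$ even if one part is a vertex too small. Join $v$ to each vertex of $V\setminus V_i$ independently with probability $p$. This creates no defect edges, so it suffices to show that the result is $H$-free with probability at least $e^{-d/100}$.

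Let $N=\sum_Ap^{\deg_A(v)}$, summed over the copies $A$ through $v$ whose pairs at $v$ are crossing and whose other pairs lie in $G'$. Given $G'$, Harris's inequality bounds the required probability from below by $e^{-2N}$. Every such $A$ has an internal pair, so Lemma~\ref{lemApriori}(2) gives $\E N=O(n^{h-1}p^{k-1}q)=O(\mu nq)\le d/200$. Now apply Jensen's inequality.
\end{proof}

\section{Uniqueness of partitions}\label{secUnique}

\begin{lemma}\label{lemUnique}
Let $\Pi$ be a balanced partition of $[n]$, and sample $G$ from $\P_\Pi$. Except with negligible probability, $\Pi$ is the only partition into $r$ parts, up to their order, whose defect graph has maximum degree at most $d$.
\end{lemma}

\begin{proof}
Put $\xi=1/(1000r^3)$. We first check that two events fail with negligible probability.

(a) \emph{Every vertex has at least $pn/(4r)$ neighbours in each part other than its own.} The possible sets of defect edges at a vertex $v\in V_i$ have total weight $e^{O(d\log\mu)}$. By Chernoff's inequality, the graphs in which $v$ violates (a) therefore have weight at most
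\[
Z_{\Pi'}(1+\lam)^{n-n_i}e^{O(d\log\mu)-cpn},
\]
where $\Pi'$ is $\Pi$ without $v$. By Lemma~\ref{lemInsert}, this is at most $Z_\Pi e^{-cpn/2}$.

(b) \emph{Any two sets of size at least $\xi n$ in different parts are joined by more than $dn$ edges.} All possible defect graphs have total weight $e^{O(dn\log\mu)}$. So the graphs violating (b) have weight at most $4^n(1+\lam)^{e(\Pi)}e^{O(dn\log\mu)-cpn^2}$, while $Z_\Pi\ge(1+\lam)^{e(\Pi)}$.

Assume (a), (b), and the conclusion of Lemma~\ref{lemUniform} with $\Delta=pn/(10r)$. Let $(V_1',\dots,V_r')$ be a partition whose defect graph has maximum degree at most $d$. Each $V_i$ has at least $\xi n$ vertices in some class $V_j'$. By (b), no class does this for two values of $i$. After relabelling, the set $X=\bigcup_i(V_i'\setminus V_i)$ therefore has size at most $r^2\xi n=\Delta/(100p)$.

By (a), a vertex of $V_i'\setminus V_i$ has at least $pn/(4r)-d\ge2\Delta$ neighbours in $V_i\setminus V_i'\subseteq X$. So $X$ spans at least $\Delta|X|$ edges, and this forces $X=\emptyset$.
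\end{proof}

\section{The ordered regime}\label{secOrdered}

\subsection{The weight of one partition}

Fix a balanced $\Pi$. We apply Lemma~\ref{lemTree} with the complex parameter $w=(y,z)$. Crossing pairs get activity $y/(1-y)$ and centre $y$. Pairs inside $V_i$ get activity $z_ie^{M_iy^{k-1}}$ and centre $0$. By~\eqref{eqXi}, we have the following identities of formal power series:
\begin{equation}\label{eqFormal}
\sum_iz_i\partial_{z_i}\log\Xi=\sum_{x\text{ internal}}\pi(x),\qquad\log\Xi(y,0)=0.
\end{equation}

\begin{lemma}\label{lemRegion}
There is a constant $\alpha>0$ with the following property. Let $p\le\rho\le n^\gamma p_*$, and put $\nu=n^{h-2}\rho^{k-1}$ and $\zeta=\alpha^2\rho/\nu^2$. Then~\eqref{eqHyp} holds on $\mathbb D=\{|y|\le\rho,\ \|z\|_\infty\le\zeta\}$, with $\omega_x=\alpha\rho/\nu$ for crossing $x$ and $\omega_x=2\zeta$ for internal $x$. Moreover, $|\Phi_{S,x}(u)|\le2\|z\|_\infty$ for internal $x$.
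\end{lemma}

\begin{proof}
Implicit constants in this proof do not depend on $\alpha$. Note that $1\le\nu\le n^{k\gamma}$. All inputs have modulus at most $2\rho$, and the inputs at internal pairs have modulus at most $6\zeta$. We estimate the sum of $|\prod_bu_{ab}|$ over various classes of live copies.

By~\eqref{eqPins}, the copies that meet $P$ contribute $O(n^{-8k\gamma})=o(1/\nu)$. The copies that avoid $P$ and contain an internal pair other than $x$ contribute $O(n^{h-2}\rho^{k-2}\zeta)=O(\alpha^2/\nu)$.

If $x$ is crossing, there are no other copies. Then $Q=\frac y{1-y}(1+O(\alpha^2/\nu))$, and so $\Phi_{S,x}(u)=y+O(\alpha^2\rho/\nu)$. This is within $\omega_x$ of $y$ if $\alpha$ is small.

If $x\subset V_i$, it remains to consider the copies that avoid $P$ and have $A_\ins=\{x\}$. Those that are not clean contribute $O(L\nu/n)=o(1)$. There are $M_i-O(Ln^{h-3})$ clean copies. They are all live, and each has $\prod_bu_{ab}=y^{k-1}+O(\alpha\rho^{k-1}/\nu)$. The quadratic terms in the logarithm of the product in~\eqref{eqRec} total $O(\nu\rho^{k-1})=o(1)$. Therefore
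\[
Q=z_ie^{M_iy^{k-1}}\cdot e^{-M_iy^{k-1}+O(\alpha)}=z_ie^{O(\alpha)}.
\]
For small $\alpha$ this gives $|\Phi_{S,x}(u)|\le2|z_i|\le\omega_x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propExpansion}]
Write $g(y,z)=\sum_{x\text{ internal}}\pi^L(x)$, and let $g_j$ be its homogeneous part of degree $j$. These functions do not depend on the choice of $\rho$ in Lemma~\ref{lemRegion}.

\emph{Bounding the coefficients.} Take $\rho=2Rp$. If $|y|\le2p$ and $\|z\|_\infty\le q$, then $(Ry,Rz)\in\mathbb D$. Indeed, $e^{-c_1\mu}\mu^2(2R)^{2k-2}\le\alpha^2$ by the definition of $R$. We have $|g|=O(n^2\|z\|_\infty)$ on $\mathbb D$. Cauchy's estimate for the function $s\mapsto g(sy,sz)$ on $|s|\le R$ now gives
\begin{equation}\label{eqgj}
|g_j(y,z)|\le Cn^2\|z\|_\infty R^{1-j}\qquad(j\ge1).
\end{equation}
By~\eqref{eqFormal} and Lemma~\ref{lemTree}(1), for $j\le L$,
\begin{equation}\label{eqBj}
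B_j(\bn;y,z)=\int_0^1g_j(y,tz)\,\frac{dt}t,\qquad\text{and so}\qquad|B_j(\bn;y,z)|\le Cn^2\|z\|_\infty R^{1-j}.
\end{equation}

\emph{Comparing with the capped measure.} Now let $z$ be as in~\eqref{eqf}, and let $t\in[0,1]$. At the point $w=(p,tz)$, the activities are $\lam$ and $t\lam$. Let $\hat\pi_S(x)$ be the marginals of the capped measure with all caps equal to $d$. Apply Lemma~\ref{lemRegion} with $\rho=p$, so that $\nu=\mu$ and $q\le\zeta$. By parts (1) and (2) of Lemma~\ref{lemApriori}, each $\hat\pi_S(x)$ with $x$ unblocked is within $\omega_x$ of its centre.

The caps affect the derivation of~\eqref{eqRec} in only one way: pinning an internal pair should also lower two caps by one. By Lemma~\ref{lemApriori}(3), this lowering changes a partition function by a negligible fraction and changes any probability by a negligible amount. The product in~\eqref{eqOdds} has $O(n^h)$ factors, and $\omega_x\ge n^{-2}$. So $\hat\pi$ satisfies the recursion with negligible $\eta$, and Lemma~\ref{lemTree}(2) gives
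\[
\hat\pi(x)=\pi^L(x)+O(2^{-L}).
\]
For internal $x$, both $\hat\pi(x)$ and $\pi^L(x)$ are also $O(t)$.

Let $Z_{\Pi,t}$ be the capped partition function. Then $Z_{\Pi,0}=(1+\lam)^{e(\Pi)}$ and $Z_{\Pi,1}=Z_\Pi$. Also, $t\partial_t\log Z_{\Pi,t}$ is the sum of $\hat\pi(x)$ over internal $x$. Integrating and using~\eqref{eqgj} and~\eqref{eqBj}, we get
\[
\log Z_\Pi-e(\Pi)\ell=\int_0^1g(p,tz)\,\frac{dt}t+O(n^2L2^{-L})=f(\bn,\lam)+O(n^2R^{-J})+o(1).
\]
For $K$ large we have $R^{-J}\le n^{-3}$. This proves the first assertion. The bound $f=O(n^2q)$ for balanced $\bn$ follows from~\eqref{eqBj}.

\emph{Complex part sizes.} In each factor of~\eqref{eqXi}, and in the count of graphs with a given number of edges of each type, the coefficients of total degree $j$ in $(y,z)$ have degree at most $2j$ in $\bn$. This property is preserved by products and logarithms. So $B_j$ has degree at most $2j$ in $\bn$.

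The bound~\eqref{eqBj} holds at every integer point of $[n/(2r),2n/r]^r$. In each variable, apply Lagrange interpolation at $2j+1$ integer nodes with spacing $\lfloor n/(2rj)\rfloor$. This costs a factor at most $(Cj)^{2j}/(2j)!=e^{O(j)}$. Hence
\[
|B_j(\bn;y,z)|\le C^jn^2\|z\|_\infty R^{1-j}
\]
for complex $\bn$ with $|n_i-n/r|\le\beta n$, whenever $|y|\le2p$ and $\|z\|_\infty\le q$. Since $R\ge2C$, summing over $j\ge1$ and over $j\ge2$ gives the remaining assertions.
\end{proof}

\subsection{Summing over partitions}\label{secSum}

By Proposition~\ref{propExpansion} and Cauchy's estimates, for fixed $a$ and $b$,
\begin{equation}\label{eqDeriv}
\partial_{\bn}^a(\lam\partial_\lam)^bf=O(n^{2-a}q)\qquad\text{when }|\bn-\bn_0|\le\beta n/2.
\end{equation}
Here $\partial_\bn^a$ is any partial derivative of order $a$. In particular, $\tau=p(1+O(e^{-c_1\mu}+p))$.

\begin{proof}[Proof of Theorem~\ref{thmGnp}]
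By Proposition~\ref{propFirst}, it suffices to study $Z^*$ and $\P^*$. Write $\bn=\bn_0+x$, where $\sum_ix_i=0$. Then $e(\Pi)=(1-1/r)n^2/2-|x|^2/2$.

The function $f$ is symmetric in $n_1,\dots,n_r$. So on the hyperplane $\sum_ix_i=0$, its gradient at $\bn_0$ vanishes and its Hessian is the scalar $\frac12(\partial_{n_1}-\partial_{n_2})^2f$. By~\eqref{eqDeriv},
\[
\log Z_\Pi=F(\lam)-\tau|x|^2/2+o(1)\qquad\text{for }|x|\le p^{-1/2}\log n.
\]
For every balanced $\Pi$ we also have $\log Z_\Pi\le F(\lam)-p|x|^2/4+o(1)$. This follows from~\eqref{eqDeriv} if $|x|\le\beta n/2$, and from $f=O(n^2q)$ otherwise.

Since $p^{-1/2}\log n=o(\sqrt n)$, the number of ordered partitions with sizes $\bn$ is
\[
(1+o(1))\,r^{n+r/2}(2\pi n)^{-(r-1)/2}
\]
when $|x|\le p^{-1/2}\log n$, and it is never larger than this. So the range $|x|>p^{-1/2}\log n$ may be ignored, and the part sizes have the stated law. The vectors $x$ run over a translate of a lattice of covolume $\sqrt r$ in the hyperplane, and $\tau\to0$. Therefore
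\[
Z^*\sim\frac{e^{F(\lam)}}{r!}\cdot\frac{r^{n+r/2}}{(2\pi n)^{(r-1)/2}}\cdot\frac1{\sqrt r}\Big(\frac{2\pi}\tau\Big)^{(r-1)/2},
\]
which is the claimed formula.
\end{proof}

\section{The distribution of the defect edges}\label{secERG}

In this section $\mu\ge c_0\log n$, and constants may depend on $c_0$. We can then fix a constant $0<\kappa<\gamma$ with $\mu q/p\le n^{-3\kappa}$. Put $\rho=n^{\kappa/(2k)}p$. Fix a constant $J'$ with $(2\lam/\rho)^{J'}\le n^{-3}$, and let $K'$ be a sufficiently large constant.

\begin{defn}\label{defSparse}
A set $D$ of internal pairs is \emph{sparse} if it is $H$-free, $\Delta(D)\le d$, and the following hold.
\begin{enumerate}
\item For every nonempty set $W$ of at most $k$ crossing pairs,
\[
\sum_{A:\ A_\ins\subseteq D,\ A_\crs\supsetneq W}p^{|A_\crs\setminus W|}\le n^{-\kappa}.
\]
\item For every set $W$ of at most $J'$ crossing pairs, the copies $A$ with $A_\crs\subseteq W$ and $A_\ins\subseteq D$ use at most $K'$ edges of $D$ in total.
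\end{enumerate}
\end{defn}

For an $H$-free set $D$ of internal pairs, let $\cH_D$ be the hypergraph on the crossing pairs with an edge $A_\crs$ for each copy $A$ with $A_\ins\subseteq D$. Let $Z_D(\lam)$ be its independence polynomial, and let $G_D(\lam)=\sum_{j\le J'}a_j(D)\lam^j$ be the Taylor polynomial of $\log Z_D$ of degree $J'$. Define
\begin{equation}\label{eqPsi}
\psi(W)=\sum_{W'\subseteq W}(-1)^{|W\setminus W'|}G_{W'}(\lam).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmGnpERG}]
Fix a balanced $\Pi$. We first show that $D$ is sparse with probability $1-o(1)$ under $\P_\Pi$.

Let $W$ be a set of boundedly many crossing pairs, and let $P$ be a set of at most $kL$ internal pairs. Then
\begin{equation}\label{eqStep}
\sum_{A:\ A\cap W\ne\emptyset,\ A\not\subseteq W\cup P}p^{|A_\crs\setminus W|}q^{|A_\ins\setminus P|}=O(n^{-8k\gamma})+O(\mu q/p)\le n^{-2\kappa}.
\end{equation}
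Indeed, the copies with at least two pairs in $W\cup P$ are covered by~\eqref{eqPins}, and every other copy has an internal pair outside $P$.

Expand the $L$th moment of the sum in condition (1), adding one copy at a time. By Lemma~\ref{lemApriori}(2) and~\eqref{eqStep}, this moment is at most $n^{-2\kappa L}$. Markov's inequality and a union bound over $W$ give condition (1).

If condition (2) fails for $W$, then there is a sequence of $\lceil K'/k\rceil$ copies of the kind described there, each using an edge of $D$ not used by its predecessors. By the same two estimates, the expected number of such sequences is at most $n^{-2\kappa K'/k}$. For $K'$ large, a union bound over $W$ gives condition (2).

Now let $D$ be sparse. By condition (1), the sum in the hypothesis of Corollary~\ref{corCluster} for $\cH_D$ is at most $(kL+1)^k(6\rho/p)^kn^{-\kappa}=o(1)$. Hence
\begin{equation}\label{eqZD}
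\log Z_D(\lam')=G_D(\lam')+o(1)\qquad\text{uniformly for }0\le\lam'\le2\lam.
\end{equation}
By M\"obius inversion, $G_D(\lam)=\sum_{W\subseteq D}\psi(W)$. We claim that only sets with $|W|\le K'$ contribute.

Consider the logarithm of the multivariate independence polynomial of $\cH_{D'}$, for $D'\subseteq D$. The coefficient of a monomial depends only on the edges of $\cH_{D'}$ inside the support of that monomial. By condition (2), if the degree is at most $J'$, this coefficient depends on $D'$ only through its intersection with a fixed set of at most $K'$ edges of $D$. So the alternating sum~\eqref{eqPsi} vanishes when $W\subseteq D$ and $|W|>K'$, as claimed.

Under $\P_\Pi$, the probability of $D$ is proportional to $\lam^{|D|}Z_D(\lam)$. On sparse graphs, this agrees with the weight in Theorem~\ref{thmStructure}(2) up to a uniform factor $1+o(1)$. Proposition~\ref{propFirst} and Theorem~\ref{thmGnp} complete the proof.
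\end{proof}

\section{Results for $\cF(n,m)$}\label{secFixedM}

We use the identity $|\cF(n,m)|=\lam^{-m}Z(\lam)\,\P_\lam(|G|=m)$. By~\eqref{eqDeriv},
\begin{equation}\label{eqFder}
(\lam\partial_\lam)^bF=\Big(1-\frac1r\Big)\frac{n^2p}2\big(1+O(e^{-c_1\mu}+p)\big)\qquad(b=1,2,3).
\end{equation}
To obtain a local limit theorem, we find many independent fair coins inside $G$.

\begin{lemma}\label{lemCoins}
Sample $(\Pi,G)$ from $\P^*$. Form $G^+$ by adding each crossing non-edge of $G$ independently with probability $\lam$. Let $N$ be the number of crossing edges of $G^+$ that lie in no copy of $H$ in $G^+$. Then $N\ge cpn^2$ except with probability $O(e^{-L})$, and
\[
\big|\E[e^{i\theta|G|}\mid\Pi,G^+]\big|\le e^{-N\theta^2/8}\qquad(|\theta|\le\pi).
\]
\end{lemma}

\begin{proof}
Given $\Pi$ and $G^+$, each possible $G$ has weight proportional to $\lam^{|G|}\lam^{|G^+\setminus G|}$, which is constant. So $G$ is uniform among the $H$-free subgraphs of $G^+$ with the same defect graph. The $N$ edges in question are then present with probability $1/2$, independently of each other and of all other edges. This gives the bound $|\cos(\theta/2)|^N\le e^{-N\theta^2/8}$.

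By domination and Chernoff's inequality, $|G^+\setminus G|\ge2cpn^2$ except with negligible probability. Let $N_H$ be the number of copies of $H$ in $G^+$. Lemma~\ref{lemApriori}(2) gives $\P(W\subseteq G^+)\le(3p)^{|W_\crs|}q^{|W_\ins|}$ for $|W|\le kL$.

Expand $\E N_H^L$ one copy at a time. A copy disjoint from its predecessors contains an internal pair, so such copies contribute $O(\mu n^2q)$. By~\eqref{eqMu}, the other copies contribute $O(L^k\mu)$. Thus $\E N_H^L\le(C\mu n^2q)^L$ if $n^2q\ge L^k$, and $\E N_H^L\le(C\mu L^k)^L$ otherwise. In either case, Markov's inequality gives $kN_H\le cpn^2$ except with probability $e^{-L}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCount}]
Enlarge $C$ and $K$ so that Theorem~\ref{thmGnp} applies, with the given $J$, for all $\lam\in[p_0/3,3p_0]$. By~\eqref{eqFder}, the function $\lam F'(\lam)$ is increasing on $[p_0/2,2p_0]$ and takes the value $m$ there. Fix this solution $\lam$. Then $\sigma^2=\Theta(pn^2)$, and the last sentence of the theorem follows from~\eqref{eqDeriv} and~\eqref{eqFder}.

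For fixed real $s$, replacing $\lam$ by $\lam e^{s/\sigma}$ changes $\tau$ by a factor $1+o(1)$. So Theorem~\ref{thmGnp} and~\eqref{eqFder} give
\[
\E_\lam e^{s(|G|-m)/\sigma}=e^{-sm/\sigma}\,\frac{Z(\lam e^{s/\sigma})}{Z(\lam)}\longrightarrow e^{s^2/2}.
\]
Hence $(|G|-m)/\sigma$ converges to a standard normal variable. By Lemma~\ref{lemCoins} and Proposition~\ref{propFirst},
\[
|\E_\lam e^{i\theta|G|}|\le e^{-c\sigma^2\theta^2}+O(e^{-L})\qquad(|\theta|\le\pi).
\]
Fourier inversion and dominated convergence now give $\P_\lam(|G|=m)\sim(2\pi\sigma^2)^{-1/2}$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmSharp}]
We first count the $r$-partite graphs. Lemma~\ref{lemUnique}, Section~\ref{secSum} and the proof just given apply unchanged when defect edges are forbidden. In that case $Z_\Pi=(1+\lam)^{e(\Pi)}$, and unbalanced partitions are negligible because they have $\Omega(n^2)$ fewer crossing pairs. So the number of $r$-partite graphs with $m$ edges is given by the formula of Theorem~\ref{thmCount} with $f=0$. The corresponding activity is $\lam_0=p_0/(1-p_0)$.

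Since $\mu\to\infty$, the two formulas have asymptotically equal values of $\tau$ and of $\sigma$. Write $F_0=F-f(\bn_0,\cdot)$. By convexity in $\log\lam$, the points $\lam$ and $\lam_0$ minimize $F-m\log\lam$ and $F_0-m\log\lam$, respectively, on $[p_0/2,2p_0]$. The difference of the two minima therefore lies between $f(\bn_0,\lam)$ and $f(\bn_0,\lam_0)$.

By~\eqref{eqDeriv}, $\lam/\lam_0=1+O(e^{-c_1\mu})$. Since $R\to\infty$, the last assertion of Proposition~\ref{propExpansion} shows that both values of $f$ are $(1+o(1))\Lambda$. This proves the first statement.

In this range $n^2p_0=n^{2-1/m_2+o(1)}$, and
\[
M_1(\bn_0)p_0^{k-1}\sim(m/m_H)^{k-1}(2-1/m_2)\log n.
\]
So $\Lambda\to0$ if $m\ge(1+\eps)m_H$, and $\Lambda\to\infty$ if $m\le(1-\eps)m_H$. Theorem~\ref{thmESW} covers the values of $m$ outside the range of the first statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmStructure}]
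Part (1) follows from Theorem~\ref{thmGnp}, because $\P_\lam(|G|=m)\ge1/n$.

For part (2), work under $\P^*$. By Theorem~\ref{thmGnpERG} and Bayes' rule, it suffices to show that $\P^*(|G|=m\mid\Pi,D)\sim(2\pi\sigma^2)^{-1/2}$ with probability $1-o(1)$.

We may assume that $D$ is sparse and that $e(\Pi)\lam\sim\sigma^2$. Since $H$ is $2$-connected, $\cH_D$ has no edges of size one, and so $a_1(D)=e(\Pi)$. The coefficient bounds of Corollary~\ref{corCluster} then give $(\lam\partial_\lam)^bG_D\sim\sigma^2$ for $b=2,3$. Put $m_D=|D|+\lam G_D'(\lam)$. By~\eqref{eqZD}, conditionally on $(\Pi,D)$, the variable $(|G|-m_D)/\sigma$ is asymptotically standard normal.

Unconditionally, $(|G|-m)/\sigma$ has the same limit. Comparing characteristic functions shows that $(m_D-m)/\sigma\to0$ in probability. Finally, by Markov's inequality, for all but an $o(1)$ fraction of the pairs $(\Pi,D)$, the event $N<cpn^2$ of Lemma~\ref{lemCoins} has conditional probability at most $e^{-L/2}$. Fourier inversion, applied conditionally, finishes the proof.
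\end{proof}

\section{The first approximation}\label{secFirst}

It remains to prove Proposition~\ref{propFirst}. The \emph{weight} of a family of graphs is the sum of $\lam^{|G|}$ over its members. Put
\[
Z_0=(1+\lam)^{(1-1/r)n^2/2},\qquad\Gamma=(1+\lam)^{(1-1/r)n},\qquad j_0=\lceil n^{1-\gamma}\rceil.
\]
Counting the subgraphs of a Tur\'an graph gives $Z(\lam)\ge Z_0/2$. Note also that $j_0pn\ge n^{1+\gamma}$.

\subsection{The low-degree case}

In the next lemma, $Y$ will be either empty or a set of clones.

\begin{lemma}\label{lemLow}
There is a constant $\eps>0$ with the following property. Let $\Pi$ be a balanced partition of $V$, and let $Y\subseteq V$ with $|Y|\le\eps n$. Consider the graphs on $V$ that satisfy the following conditions:
\begin{itemize}
\item there is no edge inside $Y$;
\item there is no copy of $H$ with at most one vertex in $Y$;
\item all but at most $j_0$ vertices have at most $2\eps pn$ defect neighbours outside $Y$.
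\end{itemize}
The sum of $\lam^{|G|}e^{|D|}$ over these graphs is at most $(1+\lam)^{e(\Pi)}\exp(pn^2/\mu^{20})$.
\end{lemma}

\begin{proof}
Assume that $\eps\le1/(4r)$. Let $\Delta=\lceil pn/\mu\rceil$. Following~\cite{BMSW}, choose a maximal subgraph $U\subseteq D$ of maximum degree at most $\Delta$. Let $X$ be the set of vertices of degree $\Delta$ in $U$. Every edge of $D\setminus U$ meets $X$, and $|X|\le2\mu|U|/(pn)$. We fix $U$ and sum over the other edges.

\emph{Crossing edges.} Consider the copies $A$ with $A_\ins=\{x\}$ for some $x\in U$ and with $V(A)\cap Y\subseteq x$. None of the sets $A_\crs$ is contained in $G$. The sum of $p^{k-1}$ over these copies is at least $c\mu|U|$.

Let $W$ be a nonempty set of crossing pairs. We claim that the sum of $p^{k-1-|W|}$ over those of the copies that contain $W$ is $O(1)$. If both ends of $x$ lie in $V(W)$, there are $O(1)$ choices of $x$. Each contributes $O(1)$, by~\eqref{eqBalance} applied to $W\cup\{x\}$, or trivially if $W\cup\{x\}$ is a whole copy. Otherwise, there are $O(\Delta)$ choices of $x$ with one end in $V(W)$ and $O(n\Delta)$ choices with none. By~\eqref{eqMu}, together they contribute
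\[
O\big(\Delta n^{h-v(W)-1}p^{k-1-|W|}\big)=O(\mu\Delta/(pn))=O(1).
\]
Janson's inequality now bounds the total weight of the crossing edges by $(1+\lam)^{e(\Pi)}e^{-c_2\mu|U|}$, where $c_2>0$ does not depend on $\eps$.

\emph{Defect edges.} Give each defect edge activity $e\lam$. Choosing the exceptional vertices and the defect edges at them contributes a factor $e^{O(n+j_0pn)}$. Assign each remaining edge of $D\setminus U$ to an end in $X$. For a vertex of $X$ that is not exceptional, the possible sets of assigned edges have total weight at most
\[
(1+e\lam)^{\eps n}\cdot\eps^{-2\eps pn}(1+\eps e\lam)^{2n}=\exp\big(O(\eps\log(1/\eps))\,pn\big).
\]
For small $\eps$, the product of these bounds over $X$ is at most $e^{c_2\mu|U|/2}$. Finally,
\[
\sum_U(e\lam e^{-c_2\mu/2})^{|U|}\le\exp(Cpn^2e^{-c_2\mu/2}).
\]
Combining these estimates proves the lemma.
\end{proof}

We fix this value of $\eps$ from now on.

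\subsection{The high-degree case}

We use the container theorem~\cite[Theorem 2.2]{BMS} (see also~\cite{ST}) in the following form. Let $\cH$ be a hypergraph whose vertices are $\Theta(n^2)$ pairs and whose edges are $\Theta(n^h)$ copies of $H$. By~\eqref{eqBalance}, any $j$ vertices of $\cH$ lie in $O(p_*^{j-1}n^{h-2})$ edges, which is the hypothesis of that theorem. Its conclusion is that for every $\delta>0$, each independent set $I$ has a subset $T$ such that
\[
|T|=O_\delta(p_*n^2)\qquad\text{and}\qquad I\setminus T\subseteq\cC(T).
\]
Here the \emph{container} $\cC(T)$ depends only on $T$ and spans at most $\delta n^h$ edges of $\cH$. For any constant $M$, if $\mu$ is large enough in terms of $\delta$ and $M$, then
\begin{equation}\label{eqFinger}
\sum_T(Mp)^{|T|}\le e^{\delta pn^2}.
\end{equation}

Let $\Pi'=(V_1',\dots,V_r')$ be a balanced partition of a set $V'\subseteq[n]$, and let $G'$ be an $H$-free graph on $V'$. Let $\cN(G')$ be the family of sets $N\subseteq V'$ such that adding a new vertex with neighbourhood $N$ keeps $G'$ $H$-free. Write $\underline N=\min_i|N\cap V_i'|$, and define
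\[
w_0(G')=\sum_{N\in\cN(G'):\ \underline N>\eps pn}(e\lam)^{|N|}.
\]

\begin{lemma}\label{lemHigh}
There are constants $\eta,\delta>0$ such that the following hold.
\begin{enumerate}
\item For every such $\Pi'$, the graphs $G'$ with at most $\delta pn^2$ defect edges and with $w_0(G')>e^{-10pn}$ have weight at most $Z_0e^{-10\eta pn^2}$.
\item Under $\P_\lam$, except with negligible probability, every max cut has at most $\delta pn^2$ defect edges and has all part sizes within $n/(4r)$ of $n/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\xi>0$ with $\eps\log(1/\xi)\ge60$. Then choose $\eta$ small in terms of $\xi$, and $\delta$ small in terms of $\eta$.

(1) Let $s=\lceil\eta n\rceil$. By Markov's inequality, it suffices to show that
\begin{equation}\label{eqClone}
\sum_{G'}\lam^{|G'|}w_0(G')^s\le Z_0e^{-20spn},
\end{equation}
where the sum is over the $H$-free graphs $G'$ with at most $\delta pn^2$ defect edges.

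Add a set $Y$ of $s$ new vertices, the \emph{clones}. Let $\cH$ be the hypergraph, on the pairs of $V'\cup Y$ not inside $Y$, whose edges are the copies of $H$ with at most one vertex in $Y$. Expanding the $s$th power writes the left side of~\eqref{eqClone} as a sum over independent sets $I$ of $\cH$, in which every clone has more than $\eps pn$ neighbours in every part.

Fix $T$, and put $\cC=\cC(T)$. Call a clone \emph{thin} if it has at most $\xi n$ neighbours in $\cC$ in some part, and choose one such part for each thin clone. Let $s'$ be the number of thin clones. Define activities $\lam_x$ as follows:
\begin{itemize}
\item $\lam$ on the crossing pairs of $\Pi'$, and $\delta\lam$ on its internal pairs;
\item $e\lam/\xi$ on the pairs from a thin clone to its chosen part;
\item $e\lam$ on all other pairs at clones.
\end{itemize}
The term of the sum indexed by $I$ is at most $\delta^{-\delta pn^2}\xi^{\eps pns'}\prod_{x\in I}\lam_x$. Let $e_\cC$ be the number of crossing pairs of $\Pi'$ in $\cC$. Then the terms with $T\subseteq I\subseteq T\cup\cC$ total at most
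\begin{equation}\label{eqContainer}
(3p/\xi)^{|T|}\,\delta^{-\delta pn^2}e^{\delta\lam n^2}\cdot(1+\lam)^{e_\cC}\,e^{6spn}\,\xi^{\eps pns'}.
\end{equation}

We claim that $(1+\lam)^{e_\cC}\xi^{\eps pns'}\le Z_0e^{-29spn}$. This is clear if $e_\cC\le(1-1/r)n^2/2-30\eta n^2$. Otherwise $\cC$ misses at most $30\eta n^2$ crossing pairs of $\Pi'$. Since $H$ is edge-critical, deleting a suitable vertex makes it $r$-colourable. We can embed the resulting graph into the neighbourhood of any clone that is not thin. So each such clone lies in at least
\[
c\xi^{h-1}n^{h-1}-O(\eta n^{h-1})\ge\tfrac12c\xi^{h-1}n^{h-1}
\]
edges of $\cH$ inside $\cC$. As $\cC$ spans at most $\delta n^h$ edges, we get $s'\ge s/2$. The claim follows from the choice of $\xi$. Summing~\eqref{eqContainer} over $T$ with~\eqref{eqFinger} now gives~\eqref{eqClone}.

(2) By the graph removal lemma~\cite{EFR} and the stability theorem~\cite{Sim}, there is $\delta_1>0$ with the following property. Every graph on $[n]$ with at most $\delta_1n^h$ copies of $H$ and at least $(1-1/r)n^2/2-\delta_1n^2$ edges has a partition into $r$ parts with at most $\delta n^2/10$ internal edges. Apply the container theorem to all copies of $H$ on $[n]$, with a parameter much smaller than $\delta$ and $\delta_1$.

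If a container has fewer than $(1-1/r)n^2/2-\delta_1n^2$ edges, then the graphs assigned to it have weight at most $\lam^{|T|}Z_0e^{-\delta_1pn^2}$. For any other container, take the partition just described and give its internal pairs activity $e\lam$. This shows that the graphs assigned to the container that have more than $\delta pn^2$ defect edges weigh at most
\[
(e\lam)^{|T|}Z_0\exp(e\lam\delta n^2/10-\delta pn^2).
\]
Summing with~\eqref{eqFinger} proves the assertion about defect edges.

A partition with a part size more than $n/(4r)$ away from $n/r$ has $e(\Pi)\le(1-1/r)n^2/2-n^2/(32r^2)$. The graphs with at most $\delta pn^2$ defect edges for some such partition therefore have weight at most
\[
r^nZ_0\,\delta^{-\delta pn^2}\exp\big(\delta\lam n^2-pn^2/(32r^2)\big).
\]
For small $\delta$, this is a negligible fraction of $Z(\lam)$.
\end{proof}

We now use clones a second time, at a finer scale. Let
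\[
w(G')=\sum_{N\in\cN(G')}\lam^{|N|}e^{\underline N}.
\]

\begin{lemma}\label{lemFine}
Let $\Pi'$ be a balanced partition of $V'\subseteq[n]$ whose parts have size at most $3n/(2r)$. The graphs $G'\in\cG_{\Pi'}$ with $w(G')>\Gamma e^{d/50}$ have weight at most $Z_0\exp(-cpn^2/\mu^7)$.
\end{lemma}

\begin{proof}
For $1\le i\le r$, let $w_i(G')$ be the sum of $\lam^{|N|}e^{|N\cap V_i'|}$ over the sets $N\in\cN(G')$ with $|N\cap V_i'|\le\eps pn$. Then $w\le w_0+w_1+\dots+w_r$.

Add a set $Y$ of $s=\lceil n/\mu^4\rceil$ clones to $V_i'$. The resulting partition is balanced. Expanding the $s$th power and applying Lemma~\ref{lemLow} gives
\[
\sum_{G'\in\cG_{\Pi'}}\lam^{|G'|}w_i(G')^s\le(1+\lam)^{(1-1/r)(n+s)^2/2}e^{pn^2/\mu^{20}}\le Z_0\Gamma^se^{sd/200}.
\]
In the last step we used $ps=O(d/\mu)$ and $sd=\Theta(pn^2/\mu^7)$. So the graphs with $w_i(G')>\Gamma e^{d/100}$ have weight at most $Z_0e^{-sd/200}$. Graphs in $\cG_{\Pi'}$ have at most $dn\le\delta pn^2$ defect edges, so Lemma~\ref{lemHigh}(1) handles $w_0$.
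\end{proof}

\subsection{Proof of Proposition~\ref{propFirst}}

We show that the $H$-free graphs with a max cut that is unbalanced or has $\Delta(D)>d$ weigh a negligible fraction of $Z(\lam)+Z^*$.

We may discard the graphs that violate Lemma~\ref{lemHigh}(2), or Lemma~\ref{lemUniform} with $\Delta=d$. Let $\Pi$ be a max cut of a remaining graph $G$. Each vertex has at least as many neighbours in every other part as in its own. For a vertex set $X$, we write $G'=G-X$ and let $\Pi'$ be the restriction of $\Pi$. Then $N(v)\setminus X\in\cN(G')$ for every $v\in X$.

\emph{Step 1: at most $j_0$ vertices have defect degree above $2\eps pn$.} Otherwise, let $X$ consist of $j_0$ such vertices. The set $X$ spans at most $dj_0/8$ edges. So at least half of its vertices have more than $\eps pn$ neighbours in every part of $\Pi'$.

We sum over $X$, over $\Pi'$, over these vertices, over $G'$, and over the edges that meet $X$. The graphs with $w_0(G')\le e^{-10pn}$ contribute at most
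\[
(4r)^nZ(\lam)\,e^{-5pnj_0}(1+\lam)^{nj_0/2+j_0^2}\le(4r)^nZ(\lam)e^{-3pnj_0}.
\]
By Lemma~\ref{lemHigh}(1), the others contribute at most $(2r)^nZ_0e^{-10\eta pn^2+3pnj_0}$. Both bounds are negligible fractions of $Z(\lam)$, so we discard these graphs.

\emph{Step 2: $|D|\le2pn^2/\mu^{20}$.} By Step 1 and Lemma~\ref{lemLow} with $Y=\emptyset$, the graphs violating this have weight at most $r^nZ_0\exp(-pn^2/\mu^{20})$. We discard them too.

\emph{Step 3: no vertex has defect degree above $d$.} Let $X$ be the set of such vertices, and suppose that $j=|X|\ge1$. By Step 2, $j\le5n/\mu^{17}$. In particular, $\Pi'$ satisfies the hypothesis of Lemma~\ref{lemFine}, the set $X$ spans at most $dj/8$ edges, and $\lam j\le d/100$. We also have $G'\in\cG_{\Pi'}$, and
\begin{equation}\label{eqSpread}
\sum_{v\in X}\underline{N(v)\setminus X}\ge jd-2\cdot\frac{dj}8=\frac{3jd}4.
\end{equation}
By Lemma~\ref{lemFine}, the graphs with $w(G')>\Gamma e^{d/50}$ contribute at most
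\[
(2r)^nZ_0\exp\big(-cpn^2/\mu^7+O(pn^2/\mu^{17})\big),
\]
which is a negligible fraction of $Z(\lam)$. By~\eqref{eqSpread}, for fixed $X$ the other graphs contribute at most
\begin{equation}\label{eqLast}
\sum_{\Pi'}Z_{\Pi'}\,(\Gamma e^{d/50})^j\,e^{-3jd/4}\,(1+\lam)^{j^2}.
\end{equation}

Insert the vertices of $X$ into $\Pi'$ one at a time, always into a smallest part. This maps the partitions $\Pi'$ injectively to balanced partitions $\Pi''$ of $[n]$. Each inserted vertex lies in at least $(1-1/r)(n-j)$ crossing pairs. So Lemma~\ref{lemInsert} gives $Z_{\Pi'}\Gamma^j\le Z_{\Pi''}e^{jd/50}$. Hence~\eqref{eqLast} is at most $r!\,Z^*e^{-jd/2}$. Summing over the at most $n^j$ choices of $X$, and over $j\ge1$, gives a negligible fraction of $Z^*$.

We have shown that, outside a family whose weight is a negligible fraction of $Z(\lam)+Z^*$, every max cut $\Pi$ of $G$ is balanced and has $G\in\cG_\Pi$. In particular, $Z(\lam)\le(1+\text{negligible})Z^*$.

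Conversely, by Lemma~\ref{lemUnique}, all but a negligible fraction of $Z^*$ comes from graphs that lie in $\cG_\Pi$ for exactly one unordered partition $\Pi$. Such a graph has the same weight in $Z^*$ as in $Z(\lam)$. This gives the reverse inequality and the bound on the total variation distance. If such a graph also lies outside the exceptional family, then $\Pi$ is its unique max cut. \qed

\end{document}
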